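\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\bP{{\mathbf P}}
\def\bm{{\mathbf m}}
\def\bz{{\mathbf z}}
\def\fm{{\mathfrak m}}
\def\fb{{\mathfrak b}}
\def\d{{\rm d}}

\title{A cube-root law for fractional stochastic heat equations with space-time L\'evy white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
$$\frac{\partial X}{\partial t}(t,x)=-(-\Delta)^{\alpha/2}X(t,x)+X(t,x)\dot\Lambda(t,x)$$
on $\R^d$, where $\alpha\in(0,2)$ and $\dot\Lambda$ is a space-time L\'evy white noise without negative jumps. Gaussian white noise is included when $\alpha>d=1$. For decaying initial data we prove that, in every dimension and at every noise strength,
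$$\log X(t,x)=\lambda t-\tfrac32(2\kappa\beta^2t)^{1/3}+o(t^{1/3})\quad\text{in }L^1 .$$
Here $\lambda<0$ and $\kappa>0$ are deterministic, and $\beta$ is the decay index of the data. We also show that the moment Lyapunov exponents have a second-order transition at the order $d/(d+\alpha)$. The proofs reduce the long jumps of the underlying polymer to the volume of a polytope, which we compute through a hidden random walk.
\end{abstract}

\noindent{\bf AMS 2020 Mathematics subject classification}: 60H15, 60K37, 60G52, 82D60

\smallskip
\noindent{\bf Keywords and phrases}: fractional stochastic heat equation; L\'evy white noise; Lyapunov exponent; long-range directed polymer; Derrida--Retaux recursion

\allowdisplaybreaks

\section{Introduction}

The long-time behavior of stochastic heat equations with multiplicative noise has mostly been studied through moments. For Gaussian noise, Foondun and Khoshnevisan \cite{FK09} proved intermittency by estimating their exponential growth. Conus and Khoshnevisan \cite{CK12} introduced growth indices to locate the region where this growth occurs, and Chen and Dalang \cite{CD15} found that for the fractional Laplacian the region expands exponentially fast. For L\'evy noise, the theory is due to Chong and Kevei \cite{CK19} and Berger, Chong and Lacoin \cite{BCL23} for the Laplacian, and to Shiozawa and Wang \cite{SW25} for the fractional Laplacian.

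Moments of order larger than one are carried by rare realizations of the noise. They do not tell us how large the solution typically is, or how far away the peaks that feed it lie. For the Laplacian on the line with Gaussian noise, exact formulas show that the logarithm of the solution is linear in $t$ up to a random term of order $t^{1/3}$ \cite{ACQ11}. For the fractional Laplacian, the solution is the partition function of a long-range directed polymer; see \cite{C07,W16} for the lattice model and \cite{G26} for its continuum limit with stable noise. The lattice free energy is known to exist. Wei \cite{W16} showed that for $\alpha>d=1$ and Gaussian disorder the polymer of length $n$ travels a distance at least of order $n/\log^2n$. We know of no result that identifies even the order of the term following the free energy.

In this paper we determine that term, for the decaying initial data that occur in the study of growth indices.

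\subsection{Setting}

Let $\alpha\in(0,2)$. Denote by $g_t(x)\asymp t^{-d/\alpha}\wedge t|x|^{-d-\alpha}$ the heat kernel of ${\cal L}_\alpha=-(-\Delta)^{\alpha/2}$ on $\R^d$, and by $J(x)=c_{d,\alpha}|x|^{-d-\alpha}$ its jump kernel. The exponent
$$p=\frac d{d+\alpha}$$
plays a central role, because $J(x)^p\,\d x$ is scale invariant.

Let $W$ be a Gaussian space-time white noise. Let $\mu$ be an independent Poisson random measure with intensity $\nu=\d t\,\d x\,\Pi(\d z)$, where $\Pi$ is a L\'evy measure on $(0,\infty)$. For $\rho\ge0$ put
$$\Lambda(\d t,\d x)=\rho W(\d t,\d x)+\int_0^\infty z\,(\mu-\nu)(\d t,\d x,\d z).$$
\emph{We assume that $(\rho,\Pi)\neq(0,0)$, and that there is $r\in(1,2]$ with}
\begin{equation}\label{eq:A}
r<1+\frac\alpha d,\qquad \int_0^\infty z^r\,\Pi(\d z)<\infty,\qquad \rho=0\ \text{ if }\ r<2 .
\end{equation}
These are the moment conditions of the existence theorem \cite[Theorem 2.1]{SW25}. For a bounded Borel function $u_0\ge0$, let $X$ be the mild solution to
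\begin{equation}\label{eq:she}
\frac{\partial X}{\partial t}={\cal L}_\alpha X+X\dot\Lambda,\qquad X(0,\cdot)=u_0 .
\end{equation}
We say that $u_0$ has \emph{decay index} $\beta\in(0,d+\alpha]$ if $g_1*u_0(x)\asymp(1+|x|)^{-\beta}$. This holds if $u_0(x)\asymp(1+|x|)^{-\beta}$. Every compactly supported $u_0$ with positive integral has decay index $d+\alpha$.

\subsection{The cube-root law and Lyapunov exponents}

For $q\in(0,1]$ let $\gamma(q)=\lim_{t\to\infty}t^{-1}\log\E[X(t,x)^q]$, computed with $u_0\equiv1$.

\begin{thm}\label{thm1}
There are constants $\lambda\in(-\infty,0)$ and $\kappa\in(0,\infty)$, depending only on $d,\alpha,\rho,\Pi$, with the following properties.
\begin{itemize}
\item[{\rm(i)}] If $u_0$ has decay index $\beta$, then for every $x\in\R^d$,
$$\lim_{t\to\infty}\frac{\lambda t-\log X(t,x)}{t^{1/3}}=\frac32\,(2\kappa\beta^2)^{1/3}\qquad\text{in }L^1(\P).$$
\item[{\rm(ii)}] $\gamma(q)=q\lambda$ for $q\le p$, and $\gamma(q)-q\lambda\asymp(q-p)^2$ as $q\downarrow p$.
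\end{itemize}
\end{thm}

The proof also locates the relevant peaks. The mass near the origin is brought by paths that reach distance $\exp\{(1+o(1))(2\kappa t/\beta)^{1/3}\}$; see Remark \ref{rem:loc}. Unlike \cite{SW25}, we need a linear coefficient and nonnegative jumps. The constant $\kappa$ is identified as a limit in Proposition \ref{prop:sharp}, and we have no closed formula for it.

We comment on the result and on the ideas used.
\begin{itemize}
\item[(i)] The term of order $t^{1/3}$ is deterministic, and its exponent depends on neither $d$ nor $\alpha$. It thus has a different origin from the one in \cite{ACQ11}. Paths with jumps at most $L$ lose $\kappa/\log^2L$ per unit time in the exponent, while reaching distance $L$ costs $\beta\log L$ once. Part (i) is the optimum over $L$. The loss $\kappa/\log^2L$ has the form found by Brunet and Derrida \cite{BD97} for branching systems with selection and proved in \cite{BG10}. Our model has no underlying tree, and establishing this loss is the main difficulty.

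\item[(ii)] The convolution inequalities of \cite{CD15,SW25} lose a constant at each step, whereas we can lose only a factor $1+o(1)$ per long jump. We show that the logarithms of the useful jump lengths are uniformly distributed on an explicit polytope. Its volume obeys the recursion of the continuous Derrida--Retaux model \cite{DR14}; see also \cite{HMP20}, and \cite{DS26} for a Brownian representation of the critical process. This recursion has the form of Simon's $A$-equation \cite{S99}, which Gelfand--Levitan theory linearizes \cite{R03}. That suggested Lemma \ref{lem:GL}, which expresses the volume through a random walk.

\item[(iii)] We never identify the law of the path between its long jumps. It enters the upper and lower bounds through the same unknown measure, and H\"older's inequality for that measure compares successive scales. To start the comparison we use submultiplicativity of fractional moments, as in \cite{CV06}, and a tail exponent defined through hitting probabilities, as in \cite{JL1,JL2}.
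\end{itemize}

Section \ref{sec2} introduces partition functions and truncated Lyapunov exponents. Section \ref{sec3} gives a rough bound on these exponents. Section \ref{sec4} reduces them to polytope volumes, and Section \ref{sec5} deduces their sharp asymptotics. Theorem \ref{thm1}(i) is proved in Section \ref{sec6}. The Appendix contains the short-time estimates and the volume computations.

\section{Partition functions and truncated Lyapunov exponents}\label{sec2}

In this section we define $\lambda$ and the exponents from which $\kappa$ will be obtained. The letters $c,C$ denote positive constants that may change from line to line. A \emph{cell} is a set $I_x=x+[0,1)^d$ with $x\in{\mathbb Z}^d$, and $I=I_0$. A \emph{cube of scale $j$} is a cube of side $\lceil e^{j/d}\rceil$ made of cells.

Let $\bP^{x,y}_{s,t}$ be the law of the stable bridge from $(s,x)$ to $(t,y)$, multiplied by $g_{t-s}(x-y)$. For a Borel set $F$ of paths, the chaos expansion in Section \ref{app1} defines a random variable $Z_{s,t}(x,y;F)$ with the following properties.
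\begin{itemize}
\item It is nonnegative, countably additive in $F$, and has mean $\bP^{x,y}_{s,t}(F)$.
\item It factorizes as $\bP$ does: at a fixed time by the Markov property, and at a marked jump by the L\'evy system formula with kernel $J$.
\item If the paths in $F$ stay in a closed set $A$, it depends only on the noise in $[s,t]\times A$. Its law is covariant under space-time shifts and time reversal.
\end{itemize}
We write $Z_{s,t}(f,h;F)$ for its integral against measures $f(\d x)h(\d y)$. A function or a set stands for the measure with that density, a point stands for a Dirac mass, and $|f|$ is the total mass. Thus $X(t,x)=Z_{0,t}(u_0,x)$. For a cube $Q$ we put $Z_{s,t}[Q]=Z_{s,t}(Q,Q;\text{the path stays in }Q)$.

A \emph{slab} is a time interval $[m,m+1]$ with $m\in{\mathbb Z}$. Its \emph{scale}, for a given path, is the least integer $j\ge0$ such that the path has diameter at most $e^{j/d}$ on it. We write $Z^k$ for the restriction to paths whose largest scale is at most $k$, and $Z^{=k}$ for those whose largest scale equals $k$. Times are integers unless the context says otherwise.

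The next lemma is proved in Section \ref{app1}.

\begin{lem}\label{lem:slab}
\begin{enumerate}
\item[{\rm(1)}] $\bP_{0,1}^{x,y}(\text{scale}\ge j)\le Ce^{-j/p}$. For $i\le j$, the paths of scale $j$ that do not consist of two parts of diameter at most $e^{i/d}$ joined by a jump have mass at most $Ce^{-j/p-ci}$.
\item[{\rm(2)}] If $f,h$ are carried by a cube of scale $j$, then $\P(Z^{j+C}_{0,1}(f,h)\ge ce^{-j/p}|f||h|)\ge c$.
\item[{\rm(3)}] If $a(s)=Z_{0,s}(f,\R^d;\text{diameter}\le1)$, then $\P(\int_0^1a(s)\,\d s\ge c|f|)\ge c$.
\item[{\rm(4)}] If $s\in[1,2]$ and $0<\E Z_{0,s}(f,h)<\infty$, then $\|\log(Z_{0,s}(f,h)/\E Z_{0,s}(f,h))\|_2\le C$.
\end{enumerate}
\end{lem}

To \emph{cut} a $q$th moment, $q\le1$, at a slab of scale $j$ means to average over the noise in that slab by Jensen's inequality. By (1), the kernel of the slab is then replaced by $Ce^{-j/p}{\bf 1}_{\{|x-y|\le e^{j/d}\}}$. We combine this freely with $(\sum a_i)^q\le\sum a_i^q$.

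Put $\ell(n)=\E\log Z_{0,n}(I,I)\le0$. Applying (4) to one slab, conditionally on the remaining noise, gives $\ell(n+m+1)\ge\ell(n)+\ell(m)-C$. Hence
$$\lambda=\lim_{n\to\infty}\ell(n)/n\in(-\infty,0]$$
exists. \emph{From now on $Z_{s,t}$ is multiplied by $e^{-\lambda(t-s)}$.} Then $\ell(n)\le C$ and $\ell(n)=o(n)$.

\begin{lem}\label{lem:concat}
Let $Q$ be a cube of scale $j$, let $t\ge1$ and $x\ge0$, and suppose that $\varpi=\P(Z_{0,t}[Q]^p\ge e^x)>0$. Put $j'=j+\log(1/\varpi)+\log\log(t+x+3)$. There is a cube $Q'\supset I$ of scale $j'+C$ such that
$$\E\log Z_{0,m(t+1)}(Q',I)\ge m(x-j'-C)/p,\qquad m\ge1 .$$
Consequently, $\varpi\le Ce^{j-x}\log(t+x+3)$.
\end{lem}

\begin{proof}
Take $Q'$ containing $2\varpi^{-1}\log(t+x+3)$ disjoint translates of $Q$. Then $Z_{0,t}(Q',Q')\ge e^{x/p}$ except on an event of probability at most $(t+x+3)^{-2}$. On that event we use $Z_{0,t}(Q',Q')\ge Z_{0,t}(I,I)$ and the bound $\|\log_-Z_{0,t}(I,I)\|_2\le Ct$, which follows from Lemma \ref{lem:slab}(4). Hence $\E\log Z_{0,t}(Q',Q')\ge x/p-C$.

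Follow each of $m$ such periods by one slab. By Lemma \ref{lem:slab}(4), each slab costs at most $j'/p+C$. This proves the first claim. Adding an initial slab from $I$, using $\ell\le C$ and letting $m\to\infty$, we get $x\le j'+C$.
\end{proof}

We always parametrize $q\in(0,1]$ by $q=p(1+\theta)$. Set
$$M^k_t(\theta)=\sum_x\E[Z^k_{0,t}(I,I_x)^q],\qquad s_k(\theta)=C\sum_{j=0}^ke^{-\theta j}.$$

\begin{prop}\label{prop:rates}
Let $k_0\le k\le\infty$, where $k_0$ is a constant.
\begin{enumerate}
\item[{\rm(1)}] The limit $\Gamma_k(\theta)=\lim_tt^{-1}\log\E[Z^k_{0,t}(0,\R^d)^q]$ exists. It is bounded, convex in $\theta$, and increases to $\Gamma_\infty(\theta)\ge0$ as $k\to\infty$. Moreover $\Gamma_k(\theta)\le0$ for $\theta\le0$, and
\begin{equation}\label{eq:w}
\E[Z^k_{0,t}(Q,\R^d)^q]\le C|Q|e^{\Gamma_k(\theta)t}\quad\text{for every union $Q$ of cells.}
\end{equation}
\item[{\rm(2)}] For $j\le k$ and $t\ge1$,
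\begin{equation}\label{eq:point}
\E[Z^{=j}_{0,t}(I,I_x)^q]\le Cte^{-(1+\theta)j+\Gamma_k(\theta)t}\,{\bf 1}_{\{|x|\le Cte^{j/d}\}}.
\end{equation}
If $s_k(\theta)<\infty$, then
\begin{equation}\label{eq:M}
s_k(\theta)^{-1}e^{\Gamma_k(\theta)t}\le M^k_t(\theta)\le s_k(\theta)(t+1)^{d+1}e^{\Gamma_k(\theta)t}.
\end{equation}
\item[{\rm(3)}] For $\theta>0$, $M^\infty_t(\theta)-M^k_t(\theta)\le C\theta^{-3}(t+1)^{2d+3}e^{-\theta k+\Gamma_\infty(\theta)t}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $w_t=\E[Z^k_{0,t}(0,\R^d)^q]$. By concavity and stationarity, $\E[Z^k_{0,t}(f,\R^d)^q]\ge|f|^qw_t$ for every $f$. Thus $w_{t+s}\ge w_tw_s$, and $\Gamma_k(\theta)=\sup_tt^{-1}\log w_t$. This gives the convergence as $k\to\infty$; convexity follows from H\"older's inequality. Lemma \ref{lem:slab}(2) gives $\E[Z^k_{0,t}(I,\R^d)^q]\le Cw_{t+1}$, hence $\Gamma_k\ge-C$ and \eqref{eq:w}. Jensen's inequality gives $0\le\Gamma_\infty\le|\lambda|$.

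For $k<\infty$ we have $Z^k_{0,t}(I,\R^d)\le Z_{0,t}[Q]$ with $Q$ of scale $k+d\log(Ct)$. If $q<p$, Lemma \ref{lem:concat} shows that $w_t$ grows at most polynomially, so $w_t\le1$. Now let $k\to\infty$ and $q\uparrow p$.

(2) For \eqref{eq:point}, cut at the first slab of scale $j$ and apply \eqref{eq:w} to the part before it and to the reversed part after it. Summing over $j$ and $x$ gives the upper bound in \eqref{eq:M}. Cutting at a fixed slab gives $M^k_{t+s+1}\le s_kM^k_tM^k_s$. Together with $M^k_t\ge w_t$, this gives the lower bound.

(3) Cut at the first slab of scale larger than $k$ and use \eqref{eq:M} on both sides of it.
\end{proof}

\section{Lyapunov exponents of order $p$: a rough bound}\label{sec3}

In this section we show that truncating the jumps lowers the exponent of order $p$ by an amount that is not too small. This is where we use that the noise is nontrivial.

\begin{prop}\label{prop:rough}
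We have $\lambda<0$. For every $\delta>0$ and all large $k$, $\Gamma_k(0)\le-\exp(-k^\delta)$.
\end{prop}

For the proof we need two lemmas. Let $q_*$ be the infimum of all $q>0$ for which there are $u>1$ and finite $t_0,k$ such that
\begin{equation}\label{eq:attain}
\P\Big(\max_{t\le t_0,\,x}Z^k_{0,t}(f,I_x)\ge u|f|\Big)\ge u^{-q}\quad\text{for all $f$ carried by $I$.}
\end{equation}
Apply Lemma \ref{lem:slab}(2) to the first slab, conditionally on the later noise, and let $t_0,k\to\infty$. This shows that for finite $q\le q_*$,
\begin{equation}\label{eq:max}
\P\Big(\sup_{t,x}Z_{0,t}(I,I_x)>u\Big)\le C_qu^{-q}.
\end{equation}

\begin{lem}\label{lem:visits}
Let $q_1>q_*$. Partition $\R^d$ into cubes of a common scale, called blocks; if $q_1>1$, the blocks must be cells. There are $k_1$ and $C$, depending on $q_1$ but not on the partition, such that the following hold for $k\ge k_1$ and $N\ge3$.
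\begin{enumerate}
\item[{\rm(1)}] Suppose that $f$ gives mass at least $v$ to each of $n\le N$ blocks. With probability at least $n/(N\log^CN)$, one of these blocks $B$ satisfies $Z^k_{0,t}(f{\bf 1}_B,B')\ge vN^{1/q_1}$ for some block $B'$ and some $1\le t\le C\log N$.
\item[{\rm(2)}] Suppose that at most $N$ pairs $(t,B)$ with $t\le T$ can be reached from $f$ by the paths in $Z^k$. Put $Z^*=\max\{Z^k_{0,t}(f,B):t\le T+C\log N,\ B\text{ a block}\}$. Then
$$\sum_{t\le T}\sum_B\P(Z^k_{0,t}(f,B)\ge v)\le N\log^CN\ \P(Z^*\ge vN^{1/q_1}).$$
In particular, $\sum_{t\le T}\sum_B\E[Z^k_{0,t}(f,B)^q]\le N^{1-q/q_1}\log^CN\ \E[(Z^*)^q]$ for every $q>0$.
\end{enumerate}
\end{lem}

\begin{proof}
We first claim that for $f$ carried by a block and $u\ge2$,
\begin{equation}\label{eq:rise}
\P\Big(\max_{t\le C\log u}Z^{k_1}_{0,t}(f,\R^d)\ge u|f|\Big)\ge cu^{-q_1}.
\end{equation}
For cells, iterate \eqref{eq:attain} at successive hitting times. Let $q_1\le1$. The case of cells, with an exponent in $(q_*,q_1)$, provides $\tau$ and $M$ with $\E[(Z^{k_1}_{0,\tau}(0,\R^d)\wedge M)^{q_1}]\ge2$. By concavity, this remains true for every initial probability measure. Let $V_m$ be the product of the growth factors of the total mass over the first $m$ periods of length $\tau$, each truncated at $M$. Then $2^{-m}V_m^{q_1}$ is a submartingale. Stop it when $V_m\ge u$, or at time $C\log u$. The first case then has probability at least $\frac12(Mu)^{-q_1}$, which proves \eqref{eq:rise}.

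Take $u=N^{1/q_1}(C\log N)^{d+1}$. The event in \eqref{eq:rise} involves at most $(C'\log u)^d$ blocks. So at least $n/\log^CN$ of the given blocks yield independent trials, and each success puts mass at least $vN^{1/q_1}$ in one block. This proves (1).

For (2), let $\zeta$ be the first time at which some block has mass at least $vN^{1/q_1}$. The pairs with $t\ge\zeta$ contribute at most $N\P(\zeta\le T)$. By (1), the pairs with a given $t<\zeta$ contribute at most $N\log^CN\,\P(t<\zeta\le t+C\log N)$. Sum over $t$, and then integrate in $v$.
\end{proof}

\begin{lem}\label{lem:qstar}
$q_*=p$.
\end{lem}

\begin{proof}
If $q_*<p$, then \eqref{eq:rise} with $q_1<p$ contradicts \eqref{eq:w} with $\theta=0$.

We next show that $q_*<\bar q:=1+\alpha/d$. Suppose that $\Pi\ne0$, and choose $z_0>0$ with $\Pi(z_0,\infty)>0$. Expand $Z_{0,1}(I,I)$ over the atoms of $\mu$ with marks above $z_0$, and keep the terms with three atoms. For $1\le q<\bar q$, superadditivity of $x^q$, the Mecke formula and Jensen's inequality in the remaining noise give
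$$\E[Z_{0,1}(I,I)^q]\ge c\Big(\int_0^{1/4}\!\!\int_{|x|\le1}g_s(x)^q\,\d x\,\d s\Big)^2\ge c(\bar q-q)^{-2}.$$
If $q_*\ge\bar q$, then \eqref{eq:max} bounds the left side by $C(\bar q-q)^{-1}$, a contradiction. Suppose that $\Pi=0$, so that $\alpha>d=1$. By scaling, the $n$th Wiener chaos of $Z_{0,t}(I,I)$ has second moment at least $c_nt^{n(1-1/\alpha)-2/\alpha}$. So the second moments are unbounded, and \eqref{eq:max} gives $q_*\le2<\bar q$.

Finally suppose that $p<q_*<\bar q$. We claim that there are $A,c>0$ such that, for all $q<q_*$ close to $q_*$, all large $T$ and $k=\lceil A\log T\rceil$,
\begin{equation}\label{eq:sumlow}
\sum_{t\le T}\sum_x\E[Z^k_{0,t}(I,I_x)^q]\ge T^c.
\end{equation}
If $q_*\le1$, then by \eqref{eq:max} the $q$th moment of each truncated total mass grows at most polynomially. Hence $\Gamma_\infty(\theta)=0$, and Proposition \ref{prop:rates}(2),(3) give $M^k_t(\theta)\ge c$ for $t\le T$. If $q_*>1$, use Jensen's inequality and $\E Z^k_{0,t}(I,I_x)\ge ct^{-d/\alpha}$ for $|x|\le t^{1/\alpha}$. The sum is then at least $cT^{1-(q-1)d/\alpha}$. This proves \eqref{eq:sumlow}.

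On the other hand, apply Lemma \ref{lem:visits}(2) to cells, with $N=T^{A+d+2}$. By \eqref{eq:max} the sum is at most $C_qN^{1-q/q_1}\log^CN$. This contradicts \eqref{eq:sumlow} when $q$ and $q_1$ are close to $q_*$.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:rough}}]
If $\lambda=0$, the total mass is a martingale, and Doob's inequality gives $q_*\ge1$. Hence $\lambda<0$. The rest of the proof has four steps. In them $q_1\in(p,1)$ is close to $p$, and scales below $k_1$ are treated as equal to $k_1$.

Let $B,B'$ run over blocks of scale $j$, and put $\tilde w^j_t(\theta)=\sum_B\E[Z^j_{0,t}(I,B)^q]$. Time reversal and stationarity give $\sum_x\E[Z^j_{0,t}(B,I_x)^q]\le Ce^j\tilde w_t^j(\theta)$. Cutting at the first slab of largest scale, we obtain
\begin{equation}\label{eq:Mw}
\sum_{t\le T}M^k_t(\theta)\le1+C\sum_{j\le k}e^{-\theta j}\Big(\sum_{t\le T}\tilde w^j_t(\theta)\Big)^2.
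\end{equation}

(1) We show that there is $C_0$ such that, for large $k$,
\begin{equation}\label{eq:neg}
\Gamma_k(-1/L)\le-L^{-C_0},\qquad L\ge k.
\end{equation}
If a block has mass $u$, then for some $n,v$ with $nv\ge cu/j$ it contains $n$ cells of mass at least $v$. By Lemma \ref{lem:visits}(1), some cell later has mass $cu/j$ with probability at least $j^{-C}$. So \eqref{eq:max} shows that the largest block mass $Z^*$ issued from $I$ satisfies $\P(Z^*\ge u)\le j^Cu^{-p}$. For $\theta=-1/L$ this gives $\E[(Z^*)^q]\le j^CL$.

Lemma \ref{lem:visits}(2) with $N=(CT)^{d+1}$ now yields $\sum_{t\le T}\tilde w^j_t(\theta)\le L^CT^{1/4}$. Hence $\sum_{t\le T}M^k_t(\theta)\le L^CT^{1/2}$ by \eqref{eq:Mw}. If $\Gamma_k(\theta)\ge-1/T$, the same sum is at least $cT/k$ by \eqref{eq:M}. This is impossible for $T=L^{C_0}$ with $C_0$ large.

(2) Let $T\ge k$. For a cube $Q$ of scale $i$ put
$$U_i=e^{-i}\Big(\int_0^{2T}Z_{0,s}[Q]\,\d s\Big)^p,\qquad u_i=\E[U_i;U_i\ge1].$$
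We show that
\begin{equation}\label{eq:greedy}
\sum_{i\le2T}\log(1+u_i)\le C\log T.
\end{equation}
Let $i_1<\dots<i_m\le2T$ be scales whose spacing is a large constant. Take disjoint cubes $Q_l$ of scale $i_l$, at distance comparable to $e^{i_l/d}$ from $I$. Define $\Xi_{m+1}\equiv1$ and, for real $s$,
$$\Xi_l(s)=\Xi_{l+1}(s)+ce^{-i_l/p}\int_0^{2T}Z_{s,s+\tau}[Q_l]\,\Xi_{l+1}(s+\tau)\,\d\tau .$$
The process $\Xi_{l+1}$ is stationary and independent of the noise in $Q_l$. By concavity,
$$\E[\Xi_l^p]\ge\E[(1+cU_{i_l}^{1/p})^p]\,\E[\Xi_{l+1}^p]\ge(1+c'u_{i_l})\,\E[\Xi_{l+1}^p].$$
Let $a(s)$ be as in Lemma \ref{lem:slab}(3) with $f=I$. The integral $\int_0^1a(s)\Xi_1(s)\,\d s$ counts paths that jump through an increasing subsequence of the cubes, so it is at most $\int_0^{CT^2}Z_{0,t}(I,\R^d)\,\d t$. By \eqref{eq:w} and conditional Jensen on each slab, the latter has $p$th moment at most $CT^2$. Concavity again gives $\E[\Xi_1^p]\le CT^2$. Summing over the residue classes of scales proves \eqref{eq:greedy}.

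For $i\le i'\le i+L$, a cube of scale $i'$ contains at least $ce^{i'-i}$ disjoint cubes of scale $i$. Keeping the best of them, we get $u_{i'}\ge c\min\{1,\E[U_i;U_i\ge e^L]\}$. Therefore \eqref{eq:greedy} implies
\begin{equation}\label{eq:LlogL}
\E[U_i;U_i\ge e^L]\le CL^{-1}\log T\qquad\text{if }L\ge\log^2T\text{ and }i+L\le2T.
\end{equation}

(3) Fix $\varepsilon>0$. For $j\le k$ let $i=j+\lceil d\log(CT)\rceil$ and $N=T^{2d+4}$. A cube $Q$ of scale $i$ has $N_1\asymp T^d$ central blocks from which the paths in $Z^j$ cannot approach $\partial Q$ within time $2T$. We make three successive moves. First apply Lemma \ref{lem:visits}(2) to each central block $B$. Next apply Lemma \ref{lem:visits}(1) backwards in time, to those central blocks for which $Z^*\ge vN^{1/q_1}$. Finally shift time and apply Lemma \ref{lem:slab}(3) at the hitting time. The result is
$$N_1\sum_{t\le T}\sum_{B'}\P(Z^j_{0,t}(B,B')\ge v)\le N^2\log^CN\ \P\Big(\int_0^{2T}Z_{0,s}[Q]\,\d s\ge cvN^{2/q_1}\Big).$$
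Integrate in $v$. If $q_1$ is close enough to $p$, we get for all $L\ge0$,
\begin{equation}\label{eq:hU}
e^{-j}\sum_{t\le T}\sum_{B'}\E\big[Z^j_{0,t}(B,B')^p;\,Z^j_{0,t}(B,B')^p\ge e^{j+L}T^{-d-3}\big]\le T^\varepsilon\,\E[U_i;U_i\ge e^L].
\end{equation}

(4) Put $h_j=e^{-j}\sum_{t\ge0}\sum_{B'}\E[Z^j_{0,t}(B,B')^p]$ and $T_0=k^{4C_0}$. For $T\ge T_0$, consider the terms with $t\in(T/2,T]$ and take $L=T^{1/(2C_0)}$. By \eqref{eq:hU} and \eqref{eq:LlogL}, the values with $Z^p\ge e^{j+L}$ contribute at most $L^{-2/3}$, if $\varepsilon$ is small. The other values satisfy $Z^p\le e^2Z^{p(1-1/L)}$. By \eqref{eq:M} and \eqref{eq:neg}, they contribute at most $T^Ce^{-\sqrt T/2}$.

For $t\le T_0$ use \eqref{eq:hU} with $L=0$; the values below its threshold contribute at most $CT_0^{-2}$. Altogether $h_j\le1/k+T_0^\varepsilon u_i$, where $i$ and $u_i$ correspond to $T_0$. So \eqref{eq:greedy} gives $\sum_{j\le k}\log(1+Ch_j)\le k^{\delta/2}$ for small $\varepsilon$.

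Cutting at every slab whose scale exceeds all earlier ones shows that
$$\sum_t\tilde w^j_t(0)\le C\prod_{j'\le j}(1+Ch_{j'}).$$
Hence $\sum_tM^k_t(0)\le Ck\exp(2k^{\delta/2})$ by \eqref{eq:Mw}. The lower bound in \eqref{eq:M} completes the proof.
\end{proof}

\section{Chains of long jumps}\label{sec4}

In this section we bound the moments from above and below by integrals of polytope volumes against one and the same measure. Fix $\sigma=1/200$. For large $k$ put
$$\bar K=\lfloor k^{1-10\sigma}\rfloor,\quad\eta=k^{-\sigma/2},\quad E=k^{2\sigma},\quad n_1=\lceil k^{30\sigma}\rceil,\quad D=k^{33\sigma},\quad\Delta=\lceil k^{65\sigma}\rceil,\quad H=k^{1-12\sigma}.$$
Thus $n_1E\ll D$, $n_1D\ll\Delta$ and $n_1\Delta\ll H$. We also define
$$\epsilon(k)=-\Gamma_k(-k^{\sigma-1}),\qquad\vartheta(k)=\sup\{\theta\in[0,1/k]:\Gamma_k(\theta)\le0\},\qquad Y=k^{5\sigma}/\vartheta(\bar K).$$
By Proposition \ref{prop:rough} and convexity, $\epsilon(k)$ and $\vartheta(k)$ are at least $c\exp(-k^{\sigma/2})$. In particular $Y\le e^{k^\sigma}$.

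We first describe the polytopes. Given $y\in[0,\infty)^n$ and $u\in[0,\infty)^{n-1}$, consider the zigzag that goes up by $y_1$, down by $u_1$, up by $y_2$, and so on. Its rise over the interval $[a,b]$ is
$$R[a,b]=\sum_{i=a}^by_i-\sum_{i=a}^{b-1}u_i,\qquad R=R[1,n].$$
We call $u$ \emph{admissible} for $y$ if the zigzag never falls by more than the largest down-step involved, that is, if
\begin{equation}\label{eq:adm}
R[a,b]\ge u_{a-1}+u_b-\max_{a-1\le i\le b}u_i,\qquad2\le a\le b\le n-1 .
\end{equation}
We call $u$ a \emph{bridge} if, in addition, the zigzag starts at its minimum and ends at its maximum. Equivalently, \eqref{eq:adm} holds for all $[a,b]\ne[1,n]$ when $u_0=u_n$ exceeds all other $u_i$. A bridge satisfies $R\ge\max u_i$.

An interval $[a,b]$ is a \emph{cluster} if $u_i\le u_{a-1}\wedge u_b$ for $a\le i<b$. For a cluster, \eqref{eq:adm} reads $R[a,b]\ge u_{a-1}\wedge u_b$. It suffices to check \eqref{eq:adm} for clusters: split any other interval at its largest inner $u_i$ and use induction. We write
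$$\langle y\rangle=\prod_{i=1}^n2y_i,\qquad S=\frac16\sum_{i=1}^ny_i^2,\qquad V(y)=\int_{\{u\in[0,k]^{n-1}\text{ admissible}\}}e^{\theta R}\,\d u .$$
Adding a number to $y$ means adding it to each coordinate.

We next describe the measure. A \emph{chain} is a triple of integers $(K,n,t)$ with $\bar K/4\le K\le\bar K$, $1\le n\le3n_1$ and $0\le t\le e^{k^\sigma}$. Let $Q_z$, $z\in{\mathbb Z}^d$, be the grid of cubes of scale $K$, and let $Q=Q_0$. A path is \emph{short} if its diameter within each slab is at most $e^{(K-\Delta)/d}$. Let $A_1,\dots,A_n$ be independent copies of the process
$$A(s,s')=|Q|^{-1/p}Z_{s,s'}(Q,Q;\text{short and staying in }Q),\qquad s\le s'\text{ real}.$$
For integers $\bm=(0\le m_1<\dots<m_{n-1}<t)$, with $m_0=-1$ and $m_n=t$, set
$$\omega(\bm)=\int\prod_{i=1}^nA_i(\tau_{i-1},\tau_i)\,\d\tau,\qquad\Omega=\sum_\bm\omega(\bm),\qquad y_i=p\log A_i(m_{i-1}+1,m_i).$$
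Here $\tau_0=0$, $\tau_n=t$, and the other $\tau_i$ range over $[m_i,m_i+1]$. The part of a path on $[m_{i-1}+1,m_i]$ is its $i$th \emph{piece}. By \eqref{eq:w},
\begin{equation}\label{eq:ymom}
\E[e^{(1+\theta)y_i}]\le C,\qquad-1/\bar K\le\theta\le\vartheta(\bar K).
\end{equation}
We call $\bm$ \emph{typical} if $|p\log\omega(\bm)-\sum y_i|\le D$ and $\Omega\le e^D\omega(\bm)$. Define $c_J$ by $\int J(x)^pf(d\log|x|)\,\d x=c_J\int f(u)\,\d u$, and put
\begin{align*}
\fm(\d y)&=c_J^{n-1}\,\E\sum_{\bm\text{ typical}}\omega(\bm)\,\Omega^{p-1}\,{\bf 1}\{(y_1,\dots,y_n)\in\d y\}\quad\text{on }[\Delta/2,Y]^n,\\
\Psi(w)&=\int\langle y\rangle e^{wS}\,\fm(\d y).
\end{align*}
The function $\Psi$ is log-convex. On the support of $\fm$, shifting $y$ by $O(D)$ changes $\langle y\rangle$ by a factor $1+o(1)$ and $S$ by a factor $1+o(\eta)$.

The link with $Z$ is as follows. Let $\bz=(z_1,\dots,z_n)$ have distinct entries, and suppose that $u_i=d\log|z_{i+1}-z_i|\ge D$ for all $i$. Let $w(\bz,\bm)$ be the partition function of the paths that visit $Q_{z_1},\dots,Q_{z_n}$ in turn, are short in each cube, and jump from one cube to the next during the slabs $[m_i,m_i+1]$. Since $J$ is homogeneous of degree $-d/p$, the L\'evy system formula gives
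\begin{equation}\label{eq:chain}
w(\bz,\bm)=(1+o(1))\,|Q|^{1/p}\,\omega(\bm)\prod_{i=1}^{n-1}J(z_{i+1}-z_i).
\end{equation}
Here $A_i$ is built from the noise in $Q_{z_i}$, and the $o(1)$ has a deterministic uniform bound.

\subsection{Upper bounds}

A path on $[0,T]$ is \emph{dense} if at least $n_1$ of its slabs have scale larger than $\bar K/2$. Otherwise it is \emph{sparse}.

\begin{prop}\label{prop:upper}
Suppose that $|\theta|\le2k^{\sigma-1}\wedge Y^{-1}$, $T\le e^{k^\sigma}$ and $|\Gamma_k(\theta)|T\le Ck^{3\sigma}$. The contributions of dense and of sparse paths to $M^k_T(\theta)$ are at most, respectively,
\begin{gather}
e^{Ck^{3\sigma}}\max\int_{\{\sum(y_i\wedge k)^2\ge ck^{2+6\sigma}\}}V(y+2D)\,\fm(\d y)+e^{-k^{4\sigma}},\label{eq:dense}\\
e^{CE}\max\Big\{e^{\Gamma_{\bar K}(\theta)(T-t)}\int V(y+2D)\,\fm(\d y)\Big\}+e^{-k^{4\sigma}}.\label{eq:sparse}
\end{gather}
The maxima are over chains with $t\le T$. In \eqref{eq:sparse} we also allow the empty chain, for which $t=0$, the integral is $1$, and $\Psi\equiv1$.
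\end{prop}

\begin{proof}
(1) \emph{Choice of a stretch.} For a sparse path, choose $K$ such that the window $(K-\Delta,K+\Delta]$ lies in $[\bar K/2,\bar K]$ and contains the scale of no slab. Call a slab \emph{long} if its scale exceeds $K+\Delta$. We use the stretch from the first to the last long slab. Paths with fewer than two long slabs are covered by the empty chain, by \eqref{eq:M}.

For a dense path, let $K_i=\bar K/2-iH$. Let $L_i$ be the least number of consecutive slabs that contain $n_1$ slabs of scale larger than $K_i$. For some $i\le\log_2T$ we have $L_{i+1}>L_i/2$. A stretch realizing $L_i$ then contains fewer than $3n_1$ slabs of scale larger than $K_{i+1}$. Choose a window $(K-\Delta,K+\Delta]\subset[K_{i+1},K_{i+1}+H/2]$ that contains no scale from this stretch. The stretch begins and ends with a long slab, and at least $n_1$ of its slabs have scale at least $K+H/2$.

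In both cases, fix $K$, the position of the stretch, its number $n+1$ of long slabs, and the scales $K+u_0$ and $K+u_n$ of the first and last of them. There are at most $e^E$ choices. Cut at these two slabs, and let $t$ be the time between them. By \eqref{eq:M}, the parts outside the stretch contribute a factor $e^{Ck^{3\sigma}}$ in the dense case and $e^{CE+\Gamma_{\bar K}(\theta)(T-t)}$ in the sparse case.

(2) \emph{A crude bound.} Fix the positions $\bm$ and the scales $K+u_i$ of the other long slabs, and cut at all of them. Let the $i$th piece start in $Q_{z_i}$, and for the moment let $(|Q|e^{y_i})^{1/p}$ be the total mass it carries from that cube. Then \eqref{eq:ymom} still holds. The stretch contributes at most
\begin{equation}\label{eq:crude}
C^n\sum_{z_{n+1}}\E\Big(\sum_{z_1,\dots,z_n}\ \prod_{i=0}^ne^{-u_i/p}{\bf 1}_{\{|z_{i+1}-z_i|\le Ce^{u_i/d}\}}\prod_{i=1}^ne^{y_i/p}\Big)^q,
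\end{equation}
where $z_0$ is fixed. The pieces occupy disjoint times and so are independent. Summed over $\bm$ and the scales, \eqref{eq:crude} is at most $e^{CnE}$. Hence any class of terms that gains a factor $e^{-cD}$ in \eqref{eq:crude} can be absorbed in the error $e^{-k^{4\sigma}}$. This disposes of the following paths.
\begin{itemize}
\item Some long slab does not consist of two short parts and one jump. Lemma \ref{lem:slab}(1) gives a factor $e^{-cK}$.
\item Some piece, extended to the adjacent jump times, leaves its cube. It then starts in a boundary layer that contains a fraction at most $CTe^{-\Delta/d}$ of the cells. By \eqref{eq:w}, we gain this fraction.
\item For some $1\le i<n$, the cube $Q_{z_{i+1}}$ has already been used, or its distance from $Q_{z_i}$ is within $C$ side lengths of $e^{k/d}$. This leaves a fraction at most $Cne^{-\Delta/d}$ of the choices of $z_{i+1}$.
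\end{itemize}

The remaining partition function is at most $\tilde Z=\sum_\bz\sum_\bm w(\bz,\bm)$. Here $\bm$ is unrestricted, and $\bz$ runs over the sequences with distinct entries that occur for the remaining paths. They satisfy the two indicators in \eqref{eq:crude} with $i=0$ and $i=n$, and $u_i=d\log|z_{i+1}-z_i|\ge\Delta-1$. In the dense case at least $n_1$ of $u_0,\dots,u_n$ exceed $H/3$. By the third exclusion, all paths in $\tilde Z$ still have scales at most $k$.

(3) \emph{Bad terms.} Call $(\bz,\bm)$ bad in each of the following cases.

(a) Some $y_i$ exceeds $Y$. Cut only at the two slabs adjacent to this piece, and use \eqref{eq:M} before and after it. By \eqref{eq:ymom}, the contribution is at most
$$e^{Ck^{3\sigma}}\E[e^{(1+\theta)y_i};y_i>Y]\le e^{Ck^{3\sigma}-k^{5\sigma}}.$$

(b) $\bm$ is not typical. Write $\Sigma=\sum y_i$. The conditional mean of $\omega=\omega(\bm)$, given the noise outside the long slabs, is at most $C^ne^{\Sigma/p}$. Therefore
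\begin{gather*}
\E[\omega^q;\omega^p>e^{\Sigma+D}]\le\E[\omega e^{(q-1)(\Sigma+D)/p}]\le C^ne^{-cD},\qquad\E[\omega^q;\omega^p<e^{\Sigma-D}]\le C^ne^{-cD},\\
\E[\omega^q;\Omega>e^D\omega]\le e^{-qD}\E[\Omega^q]\le(CT)^ne^{-qD}.
\end{gather*}

(c) Some cluster $[a,b]\subset[1,n]$ has $R[a,b]<v-D$, where $v=u_{a-1}\wedge u_b$. Put $v^*=u_{a-1}\vee u_b$. Fix $a$, $b$, $\bm$ and the integer parts of all $u_i$. In \eqref{eq:crude}, take the sums over $z_i$ with $i\notin[a,b]$ outside the power, and apply Jensen's inequality to the noise during the pieces $a,\dots,b$. On the event considered,
$$e^{R[a,b]/p}\le e^{R[a,b]+(1/p-1)(v-D)}.$$
Given $z_{a-1}$ and $z_{b+1}$, there are at most $C^n\exp(v+\sum_{a\le i<b}u_i)$ choices of $z_a,\dots,z_b$. So the averaged sum of the weights $e^{(R[a,b]-v-v^*)/p}$ is at most $C^ne^{-v^*/p-(1/p-1)D}$. It vanishes unless $|z_{b+1}-z_{a-1}|\le Cne^{v^*/d}$. Thus the cluster and its two adjacent jumps act as a single jump with an extra factor $e^{-cD}$.

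Hence the bad part $\tilde Z_{\rm bad}$ is also absorbed in the error.

(4) \emph{Good terms.} Since $q<1$,
$$\tilde Z^q\le\tilde Z_{\rm bad}^q+\sum_{(\bz,\bm)\text{ good}}w(\bz,\bm)\Big(\sum_{\bm'}w(\bz,\bm')\Big)^{q-1}.$$
By \eqref{eq:chain} and $|\theta|nD\le1$, a good term is at most
$$C|Q|^{1+\theta}\,\omega(\bm)\Omega^{p-1}e^{\theta R}\prod_iJ(z_{i+1}-z_i)^p .$$
Each single piece is a cluster, so $y_i\ge\Delta/2$. Moreover $u$ is admissible for $y+D$. Replace the sums over the increments $z_{i+1}-z_i$ by integrals. This changes each $u_i$ by $o(1/n)$, so by \eqref{eq:adm} the new $u$ is admissible for $y+2D$. The sums over $z_1$ and $z_{n+1}$ cancel the weights of the two outer slabs up to a factor $e^E$. What remains is $\int V(y+2D)\,\fm(\d y)$.

In the dense case, the pieces between two consecutive $u_i$ exceeding $H/3$ form a cluster with rise at least $H/4$. Hence $\sum(y_i\wedge H)\ge(n_1-1)H/4$. By the Cauchy--Schwarz inequality, $\sum(y_i\wedge H)^2\ge cn_1H^2\ge ck^{2+6\sigma}$.
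\end{proof}

\subsection{Lower bounds}

\begin{prop}\label{prop:lower}
For every chain, $\Psi(0)\le e^{CE}$. If $Y\le k^{1-4\sigma}$, then also
\begin{align}
\Psi\big((1-\eta)\theta^2\big)&\le e^{CE+\Gamma_\infty(\theta)t},&&0<\theta\le4k^{\sigma-1},\label{eq:Lplus}\\
\Psi\big(-(1+\eta)(2\pi/l)^2\big)&\le e^{CE}\big(e^{-\epsilon(l)t}+e^{-D}\big),&&k^{1-\sigma}/2\le l\le k .\label{eq:Lminus}
\end{align}
\end{prop}

These are lower bounds on the Lyapunov exponents in terms of $\fm$. To prove them, we show that different bridges rarely occur in the same environment. For an integer $x\ge1$ let
$$\fb(x)=\int\big|\{u:\ u\text{ is a bridge for }y-8D\text{ with rise in }(x-1,x]\}\big|\,\fm(\d y).$$
It vanishes for $x>nY$.

\begin{lem}\label{lem:unique}
For $x\le nY$ there are a cube ${\cal Q}$ of scale $j\in[K+x,K+x+5D]$ and a random variable $0\le Z'\le Z_{0,t}[{\cal Q}]$ such that
$$\E\big[(Z')^p;\,|p\log Z'-j|\le CnD\big]\ge e^{j-E}\big(\fb(x)-e^{-D}\big).$$
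\end{lem}

\begin{proof}
Let $v=x+4D+1$, and fix a cube of indices containing about $e^v$ points. Put $u_0=u_n=v$. We \emph{select} $(\bz,\bm)$ if all of the following hold:
\begin{itemize}
\item $z_1$ lies in the fixed cube, the $z_i$ are distinct, and $u_i\in[3D,v]$;
\item $\bm$ is typical and $R\le x+CnD$;
\item every cluster, including $[1,n]$, satisfies $R[a,b]\ge u_{a-1}\wedge u_b+3D$.
\end{itemize}
Let $Z'$ be the sum of $w(\bz,\bm)$ over the selected pairs. These paths stay in a cube ${\cal Q}$ of scale $j=K+v+d\log(Cn)$.

Put $w(\bz)=\sum_\bm w(\bz,\bm)$. Suppose that $(\bz,\bm)$ is selected and that no pair with $\bz'\ne\bz$ is selected. Then $w(\bz,\bm)\le Z'\le w(\bz)$, and so $|p\log Z'-j|\le CnD$. The expectation in the lemma is therefore at least
\begin{equation}\label{eq:sel}
\sum_{\bz,\bm}\E\big[w(\bz,\bm)w(\bz)^{p-1};\ (\bz,\bm)\text{ selected, no other }\bz'\text{ selected}\big].
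\end{equation}

First ignore the uniqueness requirement. Let $\tilde u$ be a bridge counted in $\fb(x)$. By \eqref{eq:adm}, every $u=\tilde u+4D+o(1/n)$ satisfies the conditions on $u$ and on the rises. The sequences with a repeated cube contribute at most $e^{CnE-3D}$ for each $z_1$, because the jump that causes the repetition has $J^p\le Ce^{-3D}$. So by \eqref{eq:chain}, the sum without the uniqueness requirement is at least $c|Q|e^v(\fb(x)-e^{-2D})$.

Now fix $(\bz,\bm)$, and suppose that $(\bz',\bm')$ is selected with $\bz'\neq\bz$. Call a piece of the second pair \emph{old} if it has the same cube as some piece of the first pair and their time intervals meet. Otherwise call it \emph{new}. If all pieces were old, $\bz'$ would be a permutation of $\bz$ preserving the time order, so $\bz'=\bz$. Hence there is a maximal run of new pieces.

Let $v'$ be the smaller of the two values $u'_i$ that bound this run. Start at that end, and proceed until the first $u'_i\ge v'$. We obtain a cluster of new pieces with rise at least $v'+3D$. Its first or last index lies within distance $Ce^{v'/d}$ of some $z_i$. This is also true when we start at an end of the chain, since then $v'=v$.

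The variables $y'_i$ of new pieces are independent of each other and of $y_1,\dots,y_n$. Apply Markov's inequality to the exponential of the rise, using \eqref{eq:ymom}. Then sum over the integer part of $v'$, the $Cne^{v'}$ positions of the end cube, the times and the increments. Given $y_1,\dots,y_n$, such a cluster exists with probability at most $e^{CnE-3D}$.

On selection, $w(\bz,\bm)w(\bz)^{p-1}\le w(\bz,\bm)^p\le C^n|Q|e^{R+D}$. Moreover $\sum_{\bz,\bm}\E[e^R]\le e^{v+CnE}$. So the uniqueness requirement reduces \eqref{eq:sel} by at most $|Q|e^{v-3D/2}$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:lower}}]
By \eqref{eq:w}, $\E[Z_{0,t}[{\cal Q}]^q]\le Ce^{j+\Gamma_l(\theta)t}$ whenever $j+C\le l\le\infty$. We compare this with Lemma \ref{lem:unique}. For $0\le\theta\le4k^{\sigma-1}$ we get
$$e^{\theta x}\fb(x)\le e^{CE+\Gamma_\infty(\theta)t}+e^{\theta x-D}.$$
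In the cases considered, $\theta x\le\theta nY\le n\ll D$. Summing over $x$ and using Lemma \ref{lem:vol-lower}(2), we obtain the bound on $\Psi(0)$ and \eqref{eq:Lplus}.

For $\theta=-l^{\sigma-1}$ and $x\le l-2\bar K$ we get $\fb(x)\le e^{CE-\epsilon(l)t}+e^{-D}$. Summing over these $x$ and using Lemma \ref{lem:vol-lower}(1), we obtain \eqref{eq:Lminus}.
\end{proof}

\section{Lyapunov exponents near the order $p$: sharp asymptotics}\label{sec5}

In this section we combine Propositions \ref{prop:upper} and \ref{prop:lower} to compare different scales.

\begin{prop}\label{prop:sharp}
The limit
$$\kappa=\frac1{pd^2}\lim_{k\to\infty}k^2\epsilon(k)$$
exists and belongs to $(0,\infty)$. Moreover, $\Gamma_\infty(\theta)\asymp\theta^2$ as $\theta\downarrow0$.
\end{prop}

We first show that the pieces of a chain are small compared with $k$.

\begin{lem}\label{lem:tail}
For large $k$ we have $\vartheta(k)\ge c/k$, and hence $Y\le Ck^{1-5\sigma}$.
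\end{lem}

\begin{proof}
Let $c_0$ be a small constant, and suppose that $\theta=\vartheta(k)<c_0/(k\vee Y)$. Then $\Gamma_k(\theta)=0$ by continuity. Take $T=\lfloor e^{k^\sigma}\rfloor$. By \eqref{eq:M}, $M^k_T(\theta)\ge c/k$.

By \eqref{eq:dense}, Lemma \ref{lem:vol-upper}(2) and $\Psi(0)\le e^{CE}$, the dense paths contribute at most $2e^{-k^{4\sigma}}$. A sparse path has $T/(2n_1)$ consecutive slabs of scale at most $\bar K$. By convexity,
$$\Gamma_{\bar K}(\theta)\le\tfrac12\Gamma_{\bar K}(0)\le-\tfrac12\exp(-k^{\sigma/2}).$$
Cutting at both ends of these slabs and using \eqref{eq:M}, we see that the sparse paths contribute less than $e^{-k}$. This is a contradiction.

Thus $1/\vartheta(k)\le C\max\{k,k^{5\sigma}/\vartheta(\bar K)\}$ for all large $k$. Since $k^{5\sigma}\bar K=o(k)$, the assertion follows by induction on $k$.
\end{proof}

Convexity of $\Gamma_{\bar K}$ between $-\bar K^{\sigma-1}$ and $\vartheta(\bar K)$ now gives
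\begin{equation}\label{eq:ends}
\Gamma_{\bar K}(\theta)\le-ck^{-\sigma}\epsilon(\bar K),\qquad|\theta|\le2k^{\sigma-1}.
\end{equation}

\begin{lem}\label{lem:key}
Let $T\le e^{k^\sigma}$, and assume one of the following.
\begin{enumerate}
\item[{\rm(a)}] $\theta=-k^{\sigma-1}$ and $\epsilon(k)T\le Ck^{3\sigma}$. Put $w=-(1-\eta)(2\pi/k)^2$ and $\Gamma=-\epsilon(k)$.
\item[{\rm(b)}] $k^{\sigma-1}\le\theta\le2k^{\sigma-1}$, $T\le k^3$ and $\Gamma_\infty(2\theta)T\le Ck^{3\sigma}$. Put $w=(1+\eta)\theta^2$ and $\Gamma=\Gamma_\infty(\theta)$.
\end{enumerate}
Then there is a chain with $t\le T$, possibly empty, such that
\begin{equation}\label{eq:key}
e^{\Gamma T-CE}\le e^{\Gamma_{\bar K}(\theta)(T-t)}\,\Psi(w).
\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{prop:rates}(2),(3), we have $M^k_T(\theta)\ge e^{\Gamma T-E}$ and $|\Gamma_k(\theta)|T\le Ck^{3\sigma}$ in both cases. Lemma \ref{lem:vol-upper}(1),(3) give $V(y+2D)\le e^{CE}\langle y\rangle e^{wS}$.

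On the domain of integration in \eqref{eq:dense}, $S\ge ck^{2+6\sigma}$. That integral is therefore at most $e^{CE-ck^{6\sigma}}\Psi(w')$, with $w'=0$ in case (a) and $w'=4(1-\eta)\theta^2$ in case (b). By Proposition \ref{prop:lower}, the dense paths are negligible. So \eqref{eq:key} follows from \eqref{eq:sparse}.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:sharp}}]
Put $f(k)=k^2\epsilon(k)$. The proof has four steps.

(1) \emph{Lower bound for $f$.} Apply Lemma \ref{lem:key}(a) with $T=\lceil k^{3\sigma}/\epsilon(k)\rceil$. For an integer $l\in[k/4,k/2]$, interpolate $\Psi(w)$ between $\Psi(0)$ and \eqref{eq:Lminus}:
$$\Psi(w)\le e^{CE}\big(e^{-a\epsilon(l)t}+e^{-aD}\big),\qquad a=\frac{1-\eta}{1+\eta}\cdot\frac{l^2}{k^2}\ge\frac1{20}.$$
The term $e^{-aD}$ is negligible in \eqref{eq:key}. Hence $\epsilon(k)+CE/T\ge\min\{a\epsilon(l),|\Gamma_{\bar K}(\theta)|\}$. Since $E/T\le k^{-\sigma}\epsilon(k)$, \eqref{eq:ends} yields
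\begin{equation}\label{eq:mono}
f(k)\ge(1-Ck^{-\sigma/2})\min\{f(l),\,k^\sigma f(\bar K)\},\qquad k/4\le l\le k/2 .
\end{equation}
The function $f$ is positive for large $k$, and the errors are summable along dyadic scales. Thus $\liminf f>0$. By \eqref{eq:ends} again,
\begin{equation}\label{eq:ends2}
\Gamma_{\bar K}(\theta)\le-ck^{19\sigma-2},\qquad|\theta|\le2k^{\sigma-1}.
\end{equation}

(2) \emph{Upper bound for $\Gamma_\infty$.} Given a small $\theta>0$, let $k$ be the least integer with $k^{\sigma-1}\le\theta$. Put $G=\Gamma_\infty(2\theta)\vee\theta^2$, and apply Lemma \ref{lem:key}(b) with $T=\lceil k^{3\sigma}/G\rceil$. Interpolating $\Psi(w)$ between $\Psi(0)$ and \eqref{eq:Lplus} at $2\theta$, we get
$$\Gamma_\infty(\theta)\le\tfrac14(1+Ck^{-\sigma/2})\big(\Gamma_\infty(2\theta)\vee\theta^2\big).$$
Iteration gives $\Gamma_\infty(\theta)\le C\theta^2$.

(3) \emph{Upper bound for $f$.} For a large integer $l$, let $\theta=1/l$ and choose $k$ as in (2). Apply Lemma \ref{lem:key}(b) with $T=\lceil k^{3\sigma}l^2\rceil$. This time interpolate $\Psi(w)$ between \eqref{eq:Lminus} and \eqref{eq:Lplus} at $2\theta$. The weight of \eqref{eq:Lminus} tends to $3/(4+4\pi^2)>1/20$. Since $\Gamma\ge0$, we obtain
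$$e^{-CE}\le e^{\Gamma_{\bar K}(\theta)(T-t)+\Gamma_\infty(2\theta)t}\big(e^{-\epsilon(l)t/20}+e^{-D/20}\big).$$
By (2) and \eqref{eq:ends2}, this forces $t\ge T/2$. It then gives
\begin{equation}\label{eq:cross}
\epsilon(l)\le20\,\Gamma_\infty(2/l)+o(l^{-2}).
\end{equation}
Hence $f$ is bounded. Combined with (1) and the monotonicity of $\Gamma_\infty$ for $\theta\ge0$, \eqref{eq:cross} also gives $\Gamma_\infty(\theta)\ge c\theta^2$.

(4) \emph{Convergence.} Since $f\asymp1$, the minimum in \eqref{eq:mono} equals $f(l)$ for large $k$. Any $k\ge2l$ can be reached from $l$ by steps with ratios in $[2,4]$. Therefore $f(k)\ge(1-Cl^{-\sigma/2})f(l)$ for all $k\ge2l$, and so $\liminf f\ge\limsup f$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm1}(ii)}]
For $k=\infty$, the supermultiplicativity in Proposition \ref{prop:rates} holds at real times. By time reversal, $\gamma(q)$ exists and equals $q\lambda+\Gamma_\infty(q/p-1)$. The assertion follows from Propositions \ref{prop:rates}(1) and \ref{prop:sharp}.
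\end{proof}

\section{The cube-root law}\label{sec6}

In this section we prove Theorem \ref{thm1}(i). Let $f(x)=(1+|x|)^{-\beta}$ and $Z_N=Z_{0,N}(f,I)$. Put
$$\phi(k)=\frac{\beta k}d+\frac{\kappa d^2N}{k^2},\qquad\phi_*=\min_{k>0}\phi(k)=\frac32(2\kappa\beta^2N)^{1/3}.$$
The minimum is attained at $k_*=d(2\kappa N/\beta)^{1/3}$.

\subsection{Upper bounds}

\begin{prop}\label{prop:final-upper}
$\E(\log Z_N+\phi_*)_+=o(N^{1/3})$.
\end{prop}

\begin{proof}
Split $Z_N=\sum_kZ_N^{=k}$, and take $\theta=-k^{\sigma-1}$ for the $k$th term. We sum \eqref{eq:point} against $f^q$. Since $\beta q\le d$, we get
$$\E[(Z_N^{=k})^q]\le(Nk)^C\exp\{Ck^\sigma-p\beta k/d-\epsilon(k)N\}.$$
Fix a small $\delta>0$. Note that $\phi(k)\ge c(k+N^{1/3})$. By Proposition \ref{prop:sharp} and Markov's inequality, there is $k_\delta$ such that for large $N$,
\begin{equation}\label{eq:markov}
\P\big(Z_N^{=k}>e^{-(1-2\delta)\phi(k)}\big)\le e^{-p\delta\phi(k)},\qquad k>k_\delta .
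\end{equation}
By \eqref{eq:w} and time reversal, the sum of the terms with $k\le k_\delta$ has an exponentially small fractional moment. Hence $\P(\log Z_N>-(1-3\delta)\phi_*)\to0$. Finally $\E[Z_N^p]\le C$ by \eqref{eq:w}, so $\E\log_+Z_N\le C$. Letting $\delta\to0$ proves the assertion.
\end{proof}

\subsection{Lower bounds}

\begin{prop}\label{prop:final-lower}
$\E\log Z_N\ge-(1+o(1))\phi_*$.
\end{prop}

\begin{proof}
Take $k=\lceil k_*\rceil$, and apply Lemma \ref{lem:key}(a) with $T=\lceil k^{2+3\sigma}\rceil$. Since $\Psi(w)\le\Psi(0)\le e^{CE}$, \eqref{eq:ends2} forces $t\ge T/2$. It also gives $\Psi(w)\ge e^{-\epsilon(k)t-CE}$. By Lemma \ref{lem:vol-lower}(1), there is $x\le(1+2\eta)k$ with
$$\fb(x)\ge e^{-\epsilon(k)t-CE}\gg e^{-D}.$$
Lemma \ref{lem:unique} then provides a cube ${\cal Q}$ of scale $j$ and a level $x'$ with $|x'-j|\le CnD$ such that
$$\P(Z_{0,t}[{\cal Q}]^p\ge e^{x'})\ge e^{j-x'-\epsilon(k)t-CE}.$$
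In Lemma \ref{lem:concat} we therefore have $j'\le x'+\epsilon(k)t+CE\le(1+o(1))k$.

Write $N=m(t+1)+1+N'$ with $0\le N'\le t\le N^{0.7}$. On $Q'$ we have $f\ge ce^{-\beta j'/d}$. Hence
$$\E\log Z_N\ge-\frac{\beta j'}d-\frac mp\big(\epsilon(k)t+CE\big)+\ell(N')-C\ge-(1+o(1))\phi_*+\ell(N').$$
Here we used $mE\le CNE/T=o(N^{1/3})$.

The same construction, with one additional slab from $I$ to $Q'$, shows that
$$\ell(N)\ge-CN^{1/3}+\min_{N'\le N^{0.7}}\ell(N').$$
By induction, $\ell(N)\ge-C'N^{1/3}$. So the term $\ell(N')$ above is $o(N^{1/3})$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm1}(i)}]
The two propositions give $\E|\log Z_N+\phi_*|=o(N^{1/3})$. For real $t$ let $N=\lfloor t\rfloor$, and put $h(y)=(1+|y|)^{-d-\alpha}$. Apply Lemma \ref{lem:slab}(4) successively on $[0,1]$ and on $[N-1,t]$. Since $g_1*u_0\asymp f$ and $g_s(\cdot-x)\asymp h$ for $s\in[1,2]$, we get
$$\E\big|\log X(t,x)-\lambda t-\log Z_{1,N-1}(f,h)\big|\le C.$$
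In the same way $\E|\log Z_N-\log Z_{1,N-1}(f,h)|\le C$. This proves the limit. That $\lambda<0$ is part of Proposition \ref{prop:rough}.
\end{proof}

\begin{rem}\label{rem:loc}\rm
Fix $\varepsilon>0$. If $|k/k_*-1|>\varepsilon$, then $\phi(k)\ge(1+c_\varepsilon)\phi_*$. By \eqref{eq:markov} and the theorem, these $k$ carry a fraction of $Z_N$ that tends to zero in probability. A path with largest scale $k$ has diameter between $e^{(k-1)/d}$ and $Ne^{k/d}$. Hence $Z_N$ is carried by paths of diameter $\exp\{(1+o(1))(2\kappa N/\beta)^{1/3}\}$.
\end{rem}

\section{Appendix}

\subsection{Construction and short-time estimates}\label{app1}

In this part $Z$ does not include the factor $e^{-\lambda t}$. The construction follows \cite{BL22,BCL23,G26}. Let $\psi^F_n$ be the mass that the concatenation of the measures $\bP$ through the points $(s,x),(t_1,x_1),\dots,(t_n,x_n),(t,y)$ gives to $F$. Set
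$$Z_{s,t}(x,y;F)=\sum_{n\ge0}\int_{s<t_1<\dots<t_n<t}\psi^F_n\ \Lambda(\d t_1,\d x_1)\cdots\Lambda(\d t_n,\d x_n).$$
When $F$ is the whole path space, this is the Picard series for \eqref{eq:she}.

By \eqref{eq:A} and the Burkholder--Davis--Gundy inequality, the $r$th moment of the $n$th term is at most $C^n\int(\psi_n^F)^r$. The function $\psi^F_n$ is bounded by a product of $n+1$ heat kernels. We use the 3P inequality $g_u(a)\wedge g_v(b)\le Cg_{u+v}(a+b)$ of \cite{BJ07}. It shows that the smallest of these kernels is at most $C^ng_{t-s}(x-y)$. The other $n$ are integrated with $\int g_u(a)^r\,\d a=Cu^{b-1}$, where $b=1-(r-1)d/\alpha>0$. This gives the bound $C^n(t-s)^{nb}(n!)^{-b}g_{t-s}(x-y)^r$. So the series converges in $L^r$, and
\begin{equation}\label{eq:Lr}
\|Z_{0,s}(x,y;F)-\bP^{x,y}_{0,s}(F)\|_r\le Cs^{b/r}g_s(x-y),\qquad s\le2 .
\end{equation}

Now remove the jumps of the noise below $\varepsilon$ and mollify $W$ in space at scale $\varepsilon$. The series becomes a sum over finite sets of atoms. Each summand is the product of the marks and a positive Feynman--Kac functional of the paths through these atoms. The properties listed in Section \ref{sec2} hold for this expression, with locality up to distance $\varepsilon$. They pass to the $L^r$ limit as $\varepsilon\to0$.

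\begin{proof}[Proof of Lemma {\rm\ref{lem:slab}}]
(1) Let $L=e^{(j-1)/d}$. A path of diameter larger than $L$ is at some time at distance at least $L/2$ from $y$. The strong Markov property at the first such time gives the bound $CL^{-d-\alpha}$.

For the second claim, fix a small $\varepsilon>0$. By the L\'evy system formula, the paths with a jump longer than $\varepsilon L$, and with diameter larger than $e^{i/d}$ before or after it, have mass at most $CL^{-d-\alpha}e^{-\alpha i/d}$. A path without such a jump has diameter at least $L/2$ on one half of the slab. By the exponential Chebyshev inequality, this has probability $O(L^{-c/\varepsilon})$. The other half of the slab supplies a bounded density.

(2), (3) By (1), the restriction to scales at most $j+C$ retains half of $g_1(x-y)$. By \eqref{eq:Lr}, both random variables have $L^r$ norm comparable to their mean. The Paley--Zygmund inequality applies.

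(4) The positive part is controlled by Markov's inequality. For the negative part, convexity of $(\log_-)^2$ reduces the claim to Dirac masses at $x$ and $y$. Let $\tau$ be small and $N=\lceil\tau^{-b/2}\rceil$. Take $N$ cells within distance $CN$ of $y$, separated from each other by a large constant. By \eqref{eq:Lr}, outside an event of probability $CN\tau^b$, each cell receives from $x$ during $[0,\tau]$ at least half of its mean mass. The same holds for the reversed path from $y$ during $[s-\tau,s]$.

As in (2), each cell connects these two masses during $[\tau,s-\tau]$ by paths of bounded diameter, up to a constant factor, with conditional probability at least $c$. These trials are independent. Hence
$$\P\big(Z_{0,s}(x,y)<c\tau^2N^{-2(d+\alpha)}g_s(x-y)\big)\le CN\tau^b+e^{-cN}.$$
This polynomial lower tail proves (4).
\end{proof}

\subsection{Polytopes: volumes and a hidden random walk}\label{app2}

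We use the notation of Section \ref{sec4}. Let $U_n(y;x)$ be the volume of the set of bridges for $y$ with $R\le x$, where $U_1(y;x)={\bf 1}_{\{y_1\le x\}}$. Let $M_iy$ be the vector obtained by replacing $y_i,y_{i+1}$ with their sum.

\begin{lem}\label{lem:GL}
With the convention $r_0=r_n=0$,
$$U_n(y;x)=\Big|\Big\{r\in[0,\infty)^{n-1}:\ |r_i-r_{i-1}|\le y_i\le x-r_{i-1}-r_i\ \text{ for }1\le i\le n\Big\}\Big| .$$
\end{lem}

\begin{proof}
The two sides agree for $n=1$. We show that both satisfy
\begin{equation}\label{eq:DR}
U_n(y;x)=\sum_{i=1}^{n-1}\int_0^{\min y}U_{n-1}\big(M_i(y-s);x-s\big)\,\d s .
\end{equation}

For a bridge, let $u_i=s$ be the smallest down-step. Each single piece is a cluster, so $s\le\min y$. Subtract $s$ from all coordinates of $y$ and $u$. This lowers every rise by $s$, preserves the cluster conditions, and merges the pieces $i$ and $i+1$. The operation is reversible, which gives \eqref{eq:DR}.

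On the right side, let $s=\min_l(y_l-|r_l-r_{l-1}|)$. Let $r_i$ be the higher endpoint of the minimizing step. For almost every $r$, the index $i\in[1,n-1]$ is unique, and
$$r_i=\min\{r_{i-1}+y_i-s,\ r_{i+1}+y_{i+1}-s\}.$$
With this value of $r_i$, the constraints on the steps $i$ and $i+1$ for $(y-s,x-s)$ are equivalent to
$$|r_{i+1}-r_{i-1}|\le y_i+y_{i+1}-2s\le x-s-r_{i-1}-r_{i+1}.$$
This is the constraint for the merged step. The change of variables $r\mapsto(s,(r_l)_{l\ne i})$ has Jacobian $1$ in absolute value, so \eqref{eq:DR} holds again.
\end{proof}

In the rest of this part, $y\in[1,Y]^n$ for an arbitrary $Y\ge1$. For $L>0$, let ${\cal K}(r,r')$ be the composition on $[0,L]$ of the kernels ${\bf 1}_{\{|r-r'|\le y_i\}}$, $1\le i\le n$. On the whole line, $\sin(\xi r+a)$ is an eigenfunction of the $i$th kernel with eigenvalue $2\sin(\xi y_i)/\xi$. For $\xi=\pi/(L+2Y)$, the function $\sin(\xi(r+Y))$ is nonnegative on $[-Y,L+Y]$ and at least $2/(L+2)$ on $[0,L]$. Since $\sin z\le ze^{-z^2/6}$ on $[0,\pi]$, we obtain
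\begin{equation}\label{eq:band}
\iint{\cal K}(r,r')\,\d r\,\d r'\le C(L+1)^2\langle y\rangle\exp\Big(-\frac{\pi^2S}{(L+2Y)^2}\Big).
\end{equation}

\begin{lem}\label{lem:vol-lower}
\begin{enumerate}
\item[{\rm(1)}] If $x\ge30Y$, then $U_n(y;x)\ge x^{-C}\langle y\rangle\exp\{-(1+CY/x)(2\pi/x)^2S\}$.
\item[{\rm(2)}] If $0\le\theta\le c/Y$, then $\int_{\rm bridges}e^{\theta R}\,\d u\ge(2nY)^{-C}\langle y\rangle\exp\{(1-C\theta^2Y^2)\theta^2S\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $L=(x-Y)/2$. By Lemma \ref{lem:GL}, $U_n(y;x)\ge{\cal K}(0,0)$. Each kernel ${\bf 1}_{\{|r-r'|\le y_i\}}$ is totally positive of order two, and composition preserves this property \cite{KR80}. Thus ${\cal K}(0,0){\cal K}(r,r')\ge{\cal K}(0,r'){\cal K}(r,0)$, and so
$${\cal K}(0,0)\iint{\cal K}\ge\int{\cal K}(0,r)\,\d r\int{\cal K}(r,0)\,\d r .$$
For $\xi=\pi/L$, the function $\sin(\xi r)$ is nonpositive on $[-Y,0]\cup[L,L+Y]$. Use it as a test function, and compute the step adjacent to $0$ directly. Each integral on the right is then at least $c\xi\prod_i2\sin(\xi y_i)/\xi$. Together with \eqref{eq:band}, this proves (1).

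(2) Let ${\mathbf Q}$ be the uniform law on $\{r\in\R^{n-1}:|r_i-r_{i-1}|\le y_i\}$, where again $r_0=r_n=0$. This set is closed under coordinatewise maxima and minima. So increasing functions are positively correlated under ${\mathbf Q}$, by the FKG inequality \cite{KR80}. By Lemma \ref{lem:GL}, $R$ is distributed as $\max_i(r_{i-1}+y_i+r_i)$ on $\{r\ge0\}$, and this maximum is at least $2r_m$ for every $m$. Hence
$$\int_{\rm bridges}e^{\theta R}\,\d u\ge U_n(y;\infty)\,{\mathbf Q}[e^{2\theta r_m}].$$
By (1) with $x=30nY$, $U_n(y;\infty)\ge(2nY)^{-C}\langle y\rangle$.

Take independent variables $\zeta_i$, uniform on $[-y_i,y_i]$. Tilt them by $e^{\theta\zeta_i}$ for $i\le m$ and by $e^{-\theta\zeta_i}$ for $i>m$. Then ${\mathbf Q}[e^{2\theta r_m}]$ equals $\prod_i\sinh(\theta y_i)/(\theta y_i)$ times the ratio of the tilted to the untilted density of $\sum\zeta_i$ at $0$. Choose $m$ so that the tilted mean is at most $\theta\max y_i^2$ in absolute value. Both densities are log-concave, with variance comparable to $S$. A log-concave density with variance $s^2$ is at most $1/s$, and is at least $c/s$ within distance $s/9$ of its mean \cite{LV07}. So the ratio is at least $c$, which proves (2).
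\end{proof}

\begin{lem}\label{lem:vol-upper}
Let $k$ be large.
\begin{enumerate}
\item[{\rm(1)}] If $0\le\theta\le1$, then $V(y)\le k^Ce^{2\theta k}\langle y\rangle e^{\theta^2S}$.
\item[{\rm(2)}] If $0\le\theta\le c/(k\vee Y)$, then $V(y)\le k^C\langle y\rangle\exp\{-c\sum(y_i\wedge k)^2/k^2\}$.
\item[{\rm(3)}] If $\theta=-k^{\sigma-1}$ and $Y\le k^{1-3\sigma}$, then $V(y)\le e^{2k^\sigma}\langle y\rangle\exp\{-(1-Ck^{-\sigma}\log k)(2\pi/k)^2S\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\varphi(z)=\sinh(\theta z)/\theta$, with $\varphi(z)=z$ if $\theta=0$, and let $\psi=\varphi'/\varphi$. Define $F_n(y;a)$ as the integral of $\varphi((R-a)_+)$ over the bridges with all $u_i\le a$.

An admissible zigzag with $u_i\le k$ never falls by more than $k$. So it becomes a bridge for the vector $y'$ obtained by adding $k+1$ to $y_1$ and to $y_n$. Since $R\ge-k$, we have $e^{\theta R}\le C\varphi(R+k+2)$. Thus $V(y)\le CF_n(y';k)$. As in \eqref{eq:DR},
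$$F_n(y;a)=\sum_i\int_0^{a\wedge\min y}F_{n-1}\big(M_i(y-s);a-s\big)\,\d s .$$
By induction on $n$, we have $F_n\le G$ for every nonnegative $G$ with $F_1\le G$ and
\begin{equation}\label{eq:super}
\Big(\partial_a+\sum_i\partial_{y_i}\Big)G(y;a)\ge\sum_iG(M_iy;a).
\end{equation}
The identity $\varphi(z+z')=\varphi(z)\varphi(z')(\psi(z)+\psi(z'))$ shows that $G=\prod2\varphi(y_i)$ qualifies. Now (1) follows from $\varphi(z)\le ze^{\theta^2z^2/6}$ and from $\varphi(z+k+1)\le Cke^{\theta k}\varphi(z)$ for $z\ge1$.

(2) Rescale so that $k=1$ and $\theta\le1$. For $a\in[0,1]$ take
$$G(y;a)=e^{1+a}\prod_i2\varphi(y_i)e^{-b\chi(y_i)},\qquad\chi(z)=\frac{z^2}{1+z^2},\qquad b=e^{-Ma}.$$
Put $\delta=\chi(z+z')-\chi(z)-\chi(z')$. Since $\chi'\le1$, the factor $e^a$ takes care of the two end coordinates in \eqref{eq:super}. It remains to check that
$$(\psi(z)+\psi(z'))(e^{-b\delta}-1)+b(\chi'(z)+\chi'(z'))\le Mb(\chi(z)+\chi(z')).$$
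If $z\vee z'\ge1$, the left side is at most $Cb$, because $\psi(z)\le1+1/z$ and $|\delta|\le C(z\wedge z'\wedge1)$. If $z,z'\le1$, then
$$\delta=2zz'(1+O(z+z')),\qquad\psi(z)=1/z+O(z),\qquad\chi'(z)=2z+O(z^2).$$
The terms $\mp2b(z+z')$ cancel, and the left side is at most $Cb(z+z')^2$. So a large constant $M$ works. Undoing the scaling, we gain the factor $\exp\{-c\sum(y_i\wedge k)^2/k^2\}$ in (1). The assumption on $\theta$ makes $\theta^2S$ at most half of this gain.

(3) First consider the admissible $u$ whose zigzag has range at most $x$, where $x\ge k$. Adding suitable integers at most $x+1$ to $y_1$ and to $y_n$ turns it into a bridge with rise at most $x+2$. The constraints in Lemma \ref{lem:GL} then imply $r_i\le x/2+1$. We apply \eqref{eq:band} to $y_2,\dots,y_{n-1}$ and sum over the two integers. The volume of these $u$ is at most
\begin{equation}\label{eq:range}
Cx^4\langle y\rangle\exp\{-4\pi^2S/(x+4Y+2)^2\}.
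\end{equation}
For $n\le2$ this bound is trivial.

Now divide the pieces into consecutive groups with $S_l\le k^{2+\sigma}/200$. At most $1+CSk^{-2-\sigma}$ groups are needed. Let $\delta_l$ be the increase of the running maximum of the zigzag during the $l$th group. This group has range at most $k+\delta_l$, and $\sum\delta_l\le R+k$. Hence
$$e^{\theta R}\le e^{k^\sigma}\prod_le^{-|\theta|\delta_l}.$$
Each down-step between two groups contributes a factor $k$. Apply \eqref{eq:range} to each group and sum over the integer part of $\delta_l$. Since $8\pi^2S_l/k^3\le|\theta|/2$, the gain from a larger range is at most half of its penalty. Apart from its factors $2y_i$, the $l$th group therefore contributes at most $k^C\exp\{-4\pi^2S_l/(k+4Y+3)^2\}$. Multiplying these bounds proves (3).
\end{proof}

\end{document}
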